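\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{ithm}[subsection]{Theorem}
\newtheorem{icor}[subsection]{Corollary}
\newtheorem{alem}[subsection]{Lemma}
\newtheorem{aprop}[subsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{iremark}[subsection]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Zp}{\mathbf Z_p}
\newcommand{\Zbr}{\breve{\mathbf Z}_p}
\newcommand{\Fb}{\overline{\mathbf F}_p}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
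\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rdet}{rdet}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\AH}{AH}

\begin{document}

\title[Multiplicities of Fontaine--Laffaille components]{Multiplicities of
Fontaine--Laffaille components of moduli stacks of Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the multiplicity of a sufficiently deep
Fontaine--Laffaille component of the Emerton--Gee stack in every
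Breuil--M\'ezard cycle, for $\GL_n$ over an unramified $p$-adic field and for
all $n$. The multiplicity is the dimension of a generalised eigenspace of the
Gelfand--Tsetlin algebra acting on the Serre weight. This determines the Serre
weights of a general representation on such a component, together with their
multiplicities.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be an unramified extension of $\Qp$ of degree $f$, with residue field
$k$, and let $n\ge 2$. The irreducible components of the moduli stack of
$n$-dimensional mod $p$ representations of $G_K$ are labelled by Serre weights,
the irreducible $\Fb$-representations of $\GL_n(k)$. Such a labelling was found
in rank two by Caraiani, Emerton, Gee and Savitt \cite{CEGS}, and in general by
Emerton and Gee \cite{EG}. In rank two it accounts for the weight part of Serre's
conjecture: a non-Steinberg weight belongs to $\rhobar$ exactly when $\rhobar$
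lies on the component with that label \cite{CEGSb}. In higher rank the component
labelled by $\sigma$ must be replaced by the \emph{Breuil--M\'ezard cycle}
$Z_\sigma$, an integral combination of components, and to make the conjecture
explicit one needs the coefficients. Here we compute the coefficient of a deep
Fontaine--Laffaille component in every $Z_\sigma$, in every rank.

We first recall the cycles. Put $\eta=(n-1,\dots,1,0)$. For a dominant weight
$\lambda=(\lambda_j)_{j\in\Z/f\Z}\in(\Z^n)^f$, let $\cX^\lambda$ be the stack of
crystalline representations with Hodge--Tate weights $\lambda_j+\eta$, and let
$V_\lambda$ be the Weyl module of $\GL_n^f$ over $\Fb$. As $\lambda$ runs through
restricted weights, one for each Serre weight, the $V_\lambda$ form a basis of
the Grothendieck group of $\GL_n(k)$ \cite[\S3.3]{GHS}. So there are unique
cycles $Z_\sigma$ such that, for these $\lambda$, the special fibres satisfy
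\begin{equation}\label{eq:BM}
[\cX^\lambda_{\F}]=\sum_\sigma\,[V_\lambda:\sigma]\,Z_\sigma .
\end{equation}
The geometric Breuil--M\'ezard conjecture \cite[Conj.~8.2.2]{EG} can hold only
with these cycles. By the \emph{Serre weights of $\rhobar$} we mean, as in
\cite{GHS,EG}, the $\sigma$ for which $\rhobar$ lies in the support of
$Z_\sigma$.

For $\mu\in\Z^n$ write $\|\mu\|=\max_a\mu_a-\min_a\mu_a$. Say that
$\kappa\in\Z^n$ is \emph{$\delta$-deep} (in the lowest alcove) if $h=\kappa+\eta$
satisfies
\[
h_a-h_{a+1}\ge\delta\quad(1\le a<n),\qquad h_1-h_n\le p-\delta .
\]
For an $f$-tuple we take the largest of the $\|\mu_j\|$, and we ask that every
$\kappa_j$ be $\delta$-deep. For the deep weights $\kappa$ that we consider, the
special fibre of $\cX^\kappa$ is supported on a single component $\cX_\kappa$,
which we call a \emph{Fontaine--Laffaille component}.

The case of rank two suggests that $\cX_\kappa$ should occur in $Z_\sigma$ only
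when the diagonal torus $T(k)$ acts by $\kappa$ on the highest weight line of
$\sigma$. This guess becomes correct once the highest weight line is enlarged.
The \emph{Gelfand--Tsetlin algebra} is the commutative algebra generated by the
Capelli elements of $\mathfrak{gl}_1\subset\mathfrak{gl}_2\subset\dots\subset
\mathfrak{gl}_n$. If $V$ is an algebraic representation of $\GL_n^f$ over $\Fb$,
let $V\langle d\rangle$ be the generalised eigenspace of this algebra, inside the
weight space $V_d$, for the eigenvalue that it would have on a highest weight
vector of weight $d$. Set
\[
V^\natural=\bigoplus_d V\langle d\rangle .
\]
Thus $V^\natural$ is spanned by the weight vectors which the Gelfand--Tsetlin
algebra cannot tell apart from highest weight vectors. A Serre weight $\sigma$ is
the restriction of a simple algebraic representation with restricted highest
weight, so it has a $T(k)$-stable subspace $\sigma^\natural$.

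For Weyl modules this is pure combinatorics. A \emph{pattern} with top row
$\ell\in\Z^n$ is an array of integers $(\ell_{r,a})_{1\le a\le r\le n}$ with
\[
\ell_{n,a}=\ell_a,\qquad \ell_{r+1,a}\ge\ell_{r,a}>\ell_{r+1,a+1}.
\]
Its \emph{weight} $d$ is given by
$d_r+\eta_r=\sum_a\ell_{r,a}-\sum_a\ell_{r-1,a}$. Call it \emph{nested} if, as a
multiset of residues modulo $p$, each row is contained in the row above it. Then
$\dim V_\lambda\langle d\rangle$ counts nested patterns of weight $d$ with top
rows $\lambda_j+\eta$.

Write $R^\lambda_{\rhobar}$ for the framed crystalline deformation ring with
Hodge--Tate weights $\lambda_j+\eta$, and $e(\,\cdot\,)$ for Hilbert--Samuel
multiplicity. The following combines Theorems~\ref{thm:local}
and~\ref{thm:cycles}.

\begin{ithm}\label{thm:main}
Let $m\ge n$ be an integer and let $\kappa$ be $4m$-deep. There is a dense open
substack $\cU\subset\cX_\kappa$ such that the following hold for
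$\rhobar\in\cU(\Fb)$ and for all dominant $\lambda$ with $\|\lambda\|\le m(p-1)$.
\begin{enumerate}
\item The multiplicity $e(R^\lambda_{\rhobar}/\varpi)$ is the number of
$f$-tuples of nested patterns, with top rows $\lambda_j+\eta$, whose weight
agrees with $\kappa$ on $T(k)$.
\item We have
\[
e(R^\lambda_{\rhobar}/\varpi)=\sum_\sigma\,[V_\lambda:\sigma]\,
\dim\Hom_{T(k)}(\kappa,\sigma^\natural).
\]
\item For every Serre weight $\sigma$, the coefficient of $\cX_\kappa$ in
$Z_\sigma$ is $\dim\Hom_{T(k)}(\kappa,\sigma^\natural)$.
\end{enumerate}
\end{ithm}

\begin{iremark}
No genericity is required of $\sigma$, and $\lambda$ is constrained only by its
size. Part~(3) needs $\kappa$ to be $4n$-deep. For $\kappa$ near the middle of
the alcove, parts (1) and~(2) reach Hodge--Tate weights of size about $p^2/4n$.
Since $\cX^\lambda$ is closed, part~(1) shows, for $\lambda$ in this range, that
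\emph{all} points of $\cX_\kappa$ have crystalline lifts of weight $\lambda$ if
and only if a tuple of patterns as in~(1) exists.
\end{iremark}

The formula can be evaluated by hand, and it shows how far the rank two picture
is from persisting (Subsection~\ref{subsec:four}).

\begin{icor}\label{cor:main}
Let $\kappa$ be $4n$-deep and let $\rhobar$ be a general point of $\cX_\kappa$.
\begin{enumerate}
\item If $n=4$, then $\rhobar$ has exactly $2^f$ Serre weights, each with
multiplicity one. Their highest weights are obtained by replacing
$\kappa_j+\eta=(h_1,h_2,h_3,h_4)$ with $(h_2+p,h_1,h_4,h_3-p)$ at an arbitrary
set of indices $j$.
\item For any $n$, the representation $\rhobar$ has at least
$2^{f\lfloor n/4\rfloor}$ Serre weights.
\end{enumerate}
\end{icor}

The proof passes from Galois representations to differential equations. A Wach
module is a lattice with a $q$-connection, obtained by modifying its own
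Frobenius pullback along a flag. Near $\cX_\kappa$ the connection on the pullback
may be frozen. The problem is then to find the multiplicity of a certain
component in the reduction modulo $p$ of a flag variety inside the affine
Grassmannian. That component is fixed pointwise by a one-parameter group, and
this forces its multiplicity to stay constant when the $q$-connection is traded
for the ordinary connection $d/dz+\chi$, with $\chi$ a constant diagonal matrix.
For this connection a transversal slice consists of spaces of
quasi-exponentials. By a theorem of Mukhin, Tarasov and Varchenko \cite{MTV} (see
also \cite{FFR}) these form the spectrum of a Bethe algebra acting on the Weyl
module. Finally the Bethe algebra degenerates to the Gelfand--Tsetlin algebra, as
in \cite{Vin}. One expects eigenvalues to collide in such a limit, but an
estimate for the $p$-curvature shows that none collides with the one that
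concerns us.

We do not treat ramified $K$, for which we have no substitute for Wach modules,
nor the components in other alcoves, which are not fixed by a one-parameter
group. Our results are local: we prove nothing about the modularity of the
weights.

We end by comparing the theorem with earlier work. Cycles satisfying the
Breuil--M\'ezard equations for generic tame types were constructed by Le, Le
Hung, Levin and Morra \cite{LLLM}, who expected them to be reducible in general,
and by Feng and Le Hung \cite{FLH}. Other recent progress on the conjecture
includes \cite{Bar}, for small weights, and \cite{BLL}, in rank three. The
closest work to ours is \cite{FLH}, where the cycles are characteristic cycles in
an affine Springer fibre. That construction yields an algorithm, which Le Hung
and Lin have run in low rank. In particular the extra weight for $\GL_4(\Qp)$ in
Corollary~\ref{cor:main}(1) was found by them, assuming the Breuil--M\'ezard
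conjecture. Their result is reported by Ortiz \cite{Ort}, who proves a weak
automorphic counterpart. What is new here is a formula valid in all ranks. From
\cite{LLLM,FLH} we borrow the deformed affine Springer fibres, and from
\cite{FLH} the idea of recognising a cycle by its equivariant class. Lattices
graded by $\Z/p\Z$ are central to \cite{BGK}, and our use of the one-parameter
group is modelled on the very stable Higgs bundles of \cite{HH}.

\subsection{Notation and conventions}

\subsubsection*{Coefficients and weights}
Let $E/\Qp$ be a sufficiently large finite extension, with ring of integers
$\cO$, uniformiser $\varpi$ and residue field $\F$. We enlarge $E$ freely. Put
$\Zbr=W(\Fb)$. Number the embeddings $\sigma_j:k\to\F$ so that
$\sigma_j^p=\sigma_{j-1}$, and use them to embed $\GL_n(k)$ in $\GL_n(\F)^f$. The
cyclotomic character has Hodge--Tate weight $+1$, which is opposite to the sign
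in \cite{CEGS}.

Write $G=\GL_n$, $T$ for the diagonal torus, $U$ for the upper unipotent
subgroup, and $N=n(n-1)/2$. For $\mu\in\Z^n$ put $|\mu|=\sum\mu_a$. The simple
module of highest weight $\mu$ is $L(\mu)$. Throughout, $m\ge n$ is an integer
and $p\ge 8m$, as is forced by the existence of a $4m$-deep weight. We always
write $\ell=\lambda+\eta$ and $h=\kappa+\eta$. Note that $\|\lambda\|\le m(p-1)$
implies $\|\ell\|<mp$, and that if $\kappa$ is $\delta$-deep then $\kappa+\nu$ is
$(\delta-\|\nu\|)$-deep.

\subsubsection*{Lattices}
The affine Grassmannian $\Gr$ classifies lattices in $R((z))^n$, and
$\Lambda=R[[z]]^n$ is the standard one. Put $t=z^p$. We identify $n$-tuples with
diagonal matrices, so that $z^\mu$ has entries $z^{\mu_a}$. Over a field, a
lattice has \emph{position $\mu$} relative to $\Lambda$ if it lies in the
$G(R[[z]])$-orbit of $z^\mu\Lambda$, and its \emph{distance} from $\Lambda$ is
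then $\|\mu\|$. Distance satisfies the triangle inequality.

\subsubsection*{Cycles}
We use without further comment that specialisation of cycles commutes with Gysin
pullback along regular embeddings \cite[\S20.3]{Ful}.

\section{Preliminaries}

Subsection~\ref{subsec:Wach} rewrites Wach modules as lattices with connection.
Subsection~\ref{subsec:GT} defines the spaces $V\langle d\rangle$, and
Subsection~\ref{subsec:MTV} states what we need about the Bethe algebra in
characteristic zero.

\subsection{Wach modules}\label{subsec:Wach}
Let $\varphi$ and $a\in\Zp^\times$ act on $\Zp[[\pi]]$ by raising $1+\pi$ to the
powers $p$ and $a$. Put
\[
x=\sum_{a\in\mu_{p-1}}\bigl((1+\pi)^a-1\bigr),\qquad z=x+p .
\]
Up to units, $x$ is $\pi^{p-1}$ and $z$ is $\varphi(\pi)/\pi$. Hence the ring of
$\mu_{p-1}$-invariants is $\Zp[[z]]$, and $\varphi(x)$ is a unit times
$xz^{p-1}$. Modulo $p$ we have $\varphi(z)=t$. Let $\gamma$ denote the action of
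$1+p$.

\begin{lem}\label{lem:hbar}
We have $\gamma(z)=z(1+\hbar)$, where $\hbar$ is a unit times $x$ and
$\hbar(0)=p$. In $\F_p((z))$ we have $\hbar=-z+O(z^2)$ and
$\gamma(z^{-1})=z^{-1}+1-z+O(z^2)$.
\end{lem}

\begin{proof}
The points $z=0$ and $x=0$ are fixed by $\gamma$. Since $\gamma$ multiplies
$\log(1+\pi)$ by $1+p$, its derivatives there are $1+p$ and $(1+p)^{p-1}$. So
$\hbar=x\,a(z)$, with $a(0)=-1$ and
$a(p)=((1+p)^{p-1}-1)/p\equiv-1+2p\pmod{p^2}$. Thus $\hbar\equiv-z+2z^2$ modulo
$(p,z^3)$, and the last formula follows.
\end{proof}

\begin{df}
Let $R$ be an $\cO$-algebra which is finite over $\cO$ or of finite type over
$\F$. A \emph{Wach module} over $R$ is a tuple $(M_j)_{j\in\Z/f\Z}$ of free
$R[[z]]$-modules of rank $n$, each with a semilinear action of $\gamma$ that is
trivial modulo $x$, together with $\gamma$-equivariant isomorphisms
$(\varphi^*M_{j-1})[1/z]\cong M_j[1/z]$.
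\end{df}

These are the $\mu_{p-1}$-invariants in the usual Wach modules. If $R$ is
Artinian then $M[1/z]$ is an \'etale $(\varphi,\Gamma)$-module, and so defines a
representation of $G_K$ \cite{Fon}. For $R$ finite over $\cO$ one passes to the
limit. We use the following results of Berger \cite[\S III.4]{Ber}. A Wach module
over a finite flat $\cO$-algebra defines a crystalline representation. Every
lattice in a crystalline $E$-representation comes from a unique Wach module over
$\cO$. With a suitable origin for the index $j$, the position of $M_j[1/p]$
relative to $\varphi^*M_{j-1}[1/p]$ at $z=0$ is the tuple of
$\sigma_j$-labelled Hodge--Tate weights.

Write $\theta$ for the operator $(\gamma-1)/\hbar$ on $R((z))$, and $\nabla$ for
the same operator on a module. We call $\nabla$ a \emph{connection}. If it has
matrix $A$ in some basis, then after changing the basis by $\beta$ it has matrix
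\[
\beta*A=\beta^{-1}\bigl(A\gamma(\beta)+\theta\beta\bigr).
\]
For $s\in\Z^n$ put $[s]=z^s*0$. This diagonal matrix has entries
$((1+\hbar)^{s_a}-1)/\hbar$, and modulo $(p,z^{p-1})$ it depends only on $s$
modulo $p$. The Frobenius pullback of $A$ is $c\,\varphi(A)$, where
$c=\varphi(\hbar)/\hbar$ is a unit times $z^{p-1}$. So a Wach module with bases
amounts to matrices $X_j\in G(R[[z]][1/z])$, expressing the basis of $M_j$ in
terms of that of $\varphi^*M_{j-1}$, and $A_j\in M_n(R[[z]])$, such that
\begin{equation}\label{eq:Wach}
A_j=X_j*\bigl(c\,\varphi(A_{j-1})\bigr).
\end{equation}

\begin{lem}\label{lem:char0}
Let $R$ be a field containing $\Qp$, and let $\nabla$ have matrix
$A\in zM_n(R[[z]])$. There is a unique $Y\equiv1\pmod z$ with $Y*A=0$, and its
coefficients are polynomials in those of $A$. The $\nabla$-stable lattices of
position $\ell$ are the $Ygz^\ell\Lambda$ with $g\in G(R)$. On $M/zM$, for such a
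lattice $M$, the operator $\nabla$ is conjugate to $[\ell](0)$.
\end{lem}

\begin{proof}
One solves for $Y$ term by term, since $(1+p)^i\ne1$ for $i\ge1$. We may then
assume $A=0$, so that we are looking for $\gamma$-stable lattices. There is a
coordinate $z'=z+\cdots$ with $\gamma(z')=(1+p)z'$. A $\gamma$-stable lattice is
graded with respect to $z'$, so it has the form
$g(z')^\ell\Lambda=gz^\ell\Lambda$.
\end{proof}

\begin{lem}\label{lem:gauge}
Let $s\in\Z^n$ satisfy $s_a-s_b+i\not\equiv0\pmod p$ for $a\ne b$ and $|i|\le m$.
Let $H$ be the algebraic group $G(\F[z]/z^m)$ over $\F$. The scheme of matrices
$A$ modulo $z^m$ with $A(0)$ conjugate to $s$ is the $H$-orbit of $[s]$, and the
stabiliser of $[s]$ is $T$.
\end{lem}

\begin{proof}
If $A(0)=s$, then $1+z^i\beta$ changes $A$ by $z^i(s\beta-\beta s+i\beta)$ modulo
$z^{i+1}$. For $0<i<m$ this is a bijective function of $\beta$.
\end{proof}

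\subsection{Gelfand--Tsetlin subspaces}\label{subsec:GT}
Let $e_{ab}$ be the standard basis of $\mathfrak{gl}_n$, and let
$\rdet(y_{ab})=\sum_w\operatorname{sgn}(w)\,y_{1w(1)}\cdots y_{rw(r)}$ be the row
determinant. The coefficients of the Capelli polynomial
\[
C_r(\vartheta)=\rdet\bigl((\vartheta-r+a)\delta_{ab}-e_{ba}\bigr)_{1\le a,b\le r}
\]
are central in the enveloping algebra of $\mathfrak{gl}_r$ over $\Z$. On a
highest weight vector of weight $d$, the polynomial $C_r$ acts by
$\prod_{a\le r}(\vartheta-d_a-r+a)$. For $J\subset\{1,\dots,n\}$ let $C_J$ be the
Capelli polynomial of the corresponding copy of $\mathfrak{gl}_{\#J}$.

\begin{df}
Let $V$ be a finite-dimensional representation of $G$ (or of $G_1T$) over $\Fb$.
Then $V\langle d\rangle\subset V_d$ is the simultaneous generalised eigenspace on
which each $C_r$ has eigenvalue $\prod_{a\le r}(\vartheta-d_a-r+a)$. For $G^f$ we
impose this condition in each factor.
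\end{df}

The functor $V\mapsto V\langle d\rangle$ is exact. Twisting by a power of the
determinant only shifts $d$, so $\sigma^\natural$ does not depend on the
restricted highest weight chosen for $\sigma$.

\begin{lem}\label{lem:patterns}
The dimension of $V_\lambda\langle d\rangle$ is the number of nested patterns with
top row $\lambda+\eta$ and weight $d$.
\end{lem}

\begin{proof}
In characteristic zero the Gelfand--Tsetlin basis is indexed by patterns, and
$C_r$ acts on a basis vector by $\prod_a(\vartheta-\ell_{r,a}+n-r)$. The joint
eigenvalues on $V_\lambda$, counted with multiplicity, are the reductions of
these. We must therefore count the patterns of weight $d$ whose $r$th row is
congruent to a permutation of $(d_a+\eta_a)_{a\le r}$ for every $r$. These are
the nested ones.
\end{proof}

\subsection{Recollections from \texorpdfstring{\cite{MTV}}{[MTV]}}
\label{subsec:MTV}
Put $\partial=d/dz$ and $\vartheta=z\partial$. For $\chi=(\chi_1,\dots,\chi_n)$
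set
\[
\cD_\chi=z^n\rdet\bigl((\partial-\chi_a)\delta_{ab}-e_{ba}/z\bigr)
=\sum_J\Bigl(\prod_{a\notin J}(-\chi_az)\Bigr)C_J(\vartheta).
\]
The coefficients of this differential operator commute with one another and with
$T$, and they generate the \emph{Bethe algebra}. An eigenvalue of $\cD_\chi$ is a
scalar differential operator, monic of order $n$ in $\vartheta$. On a highest
weight vector of weight $\kappa$ the eigenvalue is
\[
D_{\chi,\kappa}=z^n(\partial-\chi_1-\kappa_1/z)\cdots(\partial-\chi_n-\kappa_n/z).
\]
If the $\chi_a$ are invertible we can write
\begin{equation}\label{eq:P}
\cD_\chi=\sum_{r=0}^n(-z)^{n-r}\chi_{r+1}\cdots\chi_n\,P_r(\vartheta).
\end{equation}
Here $P_r$ is a polynomial in the ratios $q_a=\chi_a/\chi_{a+1}$, and $P_r=C_r$
at $q=0$. It has degree $r$ in $\vartheta$, with scalar leading coefficient, and
$P_0=1$, $P_n=C_n$.

Suppose that $\lambda$ and $d$ have non-negative entries and $|\lambda|=|d|$.
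Over a field of characteristic zero, let $\Omega_{\lambda,d}$ be the scheme of
tuples $v=(v_a)$ of monic polynomials of degrees $d_a$ satisfying the following
Schubert condition: the span of the $e^{\chi_az}v_a$ has a basis vanishing to
orders $\ell_1,\dots,\ell_n$ at $z=0$.

\begin{thm}[Mukhin--Tarasov--Varchenko]\label{thm:MTV}
In characteristic zero, for $\chi$ outside a proper closed subset of $\A^n$, the
scheme $\Omega_{\lambda,d}$ is finite and reduced. Its geometric points index an
eigenbasis for $\cD_\chi$ in the weight $d$ subspace of the irreducible
representation of highest weight $\lambda$. The eigenvalue attached to $v$
annihilates the functions $e^{\chi_az}v_a$.
\end{thm}

\begin{proof}
For distinct $\chi_a$, the main theorems of \cite{MTV} identify the image of the
Bethe algebra on this weight space with the ring of functions on
$\Omega_{\lambda,d}$. They carry $\cD_\chi$ to the operator annihilating the
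$e^{\chi_az}v_a$, and the weight space to the coregular representation. (There
$d$ is dominant, which we may arrange by permuting the indices.) For general
$\chi$ the spectrum is simple, because by \eqref{eq:P} it is simple at $q=0$.
\end{proof}

\section{Degenerations of flag varieties}\label{sec:degenerations}

In this section and the next, weights are single elements of $\Z^n$ and the base
ring is $\Zbr$. We fix a dominant $\lambda$ such that $\|\ell\|<mp$ and the
entries of $\ell$ are distinct modulo $p$. Subsection~\ref{subsec:limits}
introduces three degenerations of the flag variety. They are compared in
Subsections~\ref{subsec:Springer} and~\ref{subsec:cyc}.

\subsection{Limit cycles}\label{subsec:limits}

\begin{df}
For $Y\in T(\Zbr[1/p][[z]])$, let $\cZ(Y)$ be the closure in $\Gr_{\Zbr}$ of the
flag variety $\{Ygz^\ell\Lambda:g\in G\}$ in the generic fibre. Let $Z(Y)$ be the
$N$-dimensional cycle of its special fibre.
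\end{df}

Every lattice $M$ on $\cZ(Y)$ satisfies
\begin{equation}\label{eq:window}
z^{\ell_1}\Lambda\subset M\subset z^{\ell_n}\Lambda ,
\end{equation}
and $\cZ(Y)$ depends only on $Y$ modulo $z^{mp}$.

\begin{lem}\label{lem:class}
The class of $Z(Y)$ in the localised $T$-equivariant Chow group of $\Gr_{\Fb}$ is
independent of $Y$.
\end{lem}

\begin{proof}
The generic fibre is $T$-equivariantly isomorphic to $Gz^\ell\Lambda$, and its
fixed points are the $z^{w\ell}\Lambda$, $w\in S_n$. The localisation formula
\cite[\S4]{Bri} writes its class as a combination of these points, with
coefficients not involving $Y$. Now specialise.
\end{proof}

We will take $Y$ to be one of
\[
Y^{\cyc}_s=(\varphi(z)/p)^{-s},\qquad
Y_{s,\epsilon}=(1+\epsilon t/p)^{-s/\epsilon},\qquad
Y_\chi=\exp(-\chi z).
\]
In the first of these $s\in\Z^n$. The coefficients of the second are polynomials
in $(s,\epsilon)\in\A^{n+1}$, and $Y_{s,0}=\exp(-st/p)$. We call
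$(s,\epsilon)$ \emph{non-resonant} if $s_a-s_b+i\epsilon$ is non-zero modulo $p$
for $a\ne b$ and $|i|\le m$.

Let $\kappa$ be $1$-deep and $\nu\in\Z^n$. The components that concern us are the
flag varieties
\[
\cF(\kappa,\nu)=t^\nu Gz^{h}\Lambda,\qquad
\cF_\chi(\kappa,\nu)=\AH(\chi z)^{-1}\cF(\kappa,\nu)
\]
in $\Gr_{\Fb}$. Here $\AH(y)=\exp(\sum_{i\ge0}y^{p^i}/p^i)\in\Zp[[y]]$ is the
Artin--Hasse exponential. For fixed $\kappa$ the $\cF(\kappa,\nu)$ are pairwise
disjoint, since they are projective and $T$-stable and have no $T$-fixed point in
common. Our goal in this section is the following comparison.

\begin{prop}\label{prop:compare}
Let $s\in\Z^n$ with $(s,1)$ non-resonant, and let $\chi\in\Zbr^n$ have distinct
entries modulo $p$. The multiplicity of $\cF(\kappa,\nu)$ in $Z(Y^{\cyc}_s)$
equals the multiplicity of $\cF_\chi(\kappa,\nu)$ in $Z(Y_\chi)$.
\end{prop}

\subsection{Deformed affine Springer fibres}\label{subsec:Springer}
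Grade $R((z))^n$ by the exponent of $z$ modulo $p$. For a graded lattice $M$ put
$M^{(i)}=z^iM\cap R((t))^n$.

\begin{df}
Let $\cG(s,\epsilon)\subset\Gr_{\Fb}$ be the closed subvariety of graded lattices
$M$ satisfying \eqref{eq:window}, such that the $n$ degrees occurring in $M/zM$
are distinct and every $M^{(i)}$ is stable under $t(\epsilon\,t\,d/dt+s)$.
\end{df}

This variety is stable under $T$ and under the loop rotations $z\mapsto\alpha z$.
The next lemma is a variant of results in \cite[\S4]{LLLM} and \cite{FLH}.

\begin{lem}\label{lem:inject}
If $(s,\epsilon)$ is non-resonant, then $\dim\cG(s,\epsilon)\le N$, and an
$N$-dimensional cycle on $\cG(s,\epsilon)$ is determined by its localised
$T$-equivariant class.
\end{lem}

\begin{proof}
A lattice in the semi-infinite orbit $U(\Fb((z)))z^\mu\Lambda$ is uniquely of the
form $M=yz^\mu\Lambda$, where $y$ is unipotent and $y_{ab}$, for $a<b$, involves
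only exponents less than $\mu_a-\mu_b$. Suppose $M\in\cG(s,\epsilon)$. As $M$ is
graded, uniqueness gives $y_{ab}=\sum_iy_{ab,i}t^i$. The $\mu_a$ are distinct
modulo $p$, and $|i|<m$ by \eqref{eq:window}.

The $b$th column of $y$ lies in $M^{(-\mu_b)}$. The stability of this module says
that
\[
\sum_i(s_a-s_b+i\epsilon)\,y_{ab,i}\,t^{i+1}+(\cdots)\in
z^{\mu_a-\mu_b}\Fb[[z]],
\]
where the omitted terms involve only entries $y_{a'b'}$ with $b'-a'<b-a$. This
expresses every coefficient of $y_{ab}$, except the highest one permitted, as a
polynomial in such entries. So the highest coefficients give a $T$-equivariant
closed immersion into $\operatorname{Lie}U$ of the intersection of
$\cG(s,\epsilon)$ with the orbit.

It follows that $\dim\cG(s,\epsilon)\le N$, and that each $N$-dimensional
component is the closure of a copy of $\operatorname{Lie}U$ centred at some
$z^\mu\Lambda$. Given a non-zero cycle, choose a component whose semi-infinite
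orbit is maximal for the closure order. No other component of the cycle contains
$z^\mu\Lambda$. The coefficient of this fixed point in the localised class is
then a non-zero integer divided by the product of the positive roots.
\end{proof}

\begin{lem}\label{lem:constant}
For non-resonant $(s,\epsilon)\in\Zbr^{n+1}$, the cycle $Z(Y_{s,\epsilon})$ is
supported on $\cG(s,\epsilon)$. The multiplicity of $\cF(\kappa,\nu)$ in it is
independent of $(s,\epsilon)$.
\end{lem}

\begin{proof}
Join two non-resonant points by a linear map $\A^1_{\Zbr}\to\A^{n+1}_{\Zbr}$,
and let $C\subset\A^1_{\Fb}$ be the open locus where it is non-resonant. Let
$\cZ\subset\A^1_{\Zbr}\times\Gr$ be the closure of the family of flag varieties
$Y_{s,\epsilon}Gz^\ell\Lambda$. In characteristic zero these lattices are graded,
with degrees $\ell_a$ modulo $z$. Their pieces $M^{(i)}$ are stable under
$Y_{s,\epsilon}\circ t\,d/dt\circ Y_{s,\epsilon}^{-1}$, and therefore under its
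multiple
\[
(p+\epsilon t)\,t\,d/dt+st .
\]
These conditions pass to the closure. So the special fibre of $\cZ$ lies in the
family $\cG$ of the varieties $\cG(s,\epsilon)$, which gives the first claim.

Let $\cY$ be a component of the special fibre of $\cZ$ over $C$. It has dimension
$N+1$. By Lemma~\ref{lem:inject} it dominates $C$ and is a component of $\cG|_C$.
Hence it is stable under the action of $\Gm$ in which $\alpha$ acts by
$z\mapsto\alpha z$ followed by $\alpha^{-p\nu}\in T$. The fixed locus of this
action on $\Gr$ is the disjoint union of the $t^\nu Gz^\mu\Lambda$ for dominant
$\mu$, and $\cF(\kappa,\nu)$ is one of its connected components.

Suppose that some fibre of $\cY\to C$ contains $\cF(\kappa,\nu)$. Choose a
$\Gm$-stable affine open $\Spec R\subset\cY$ meeting this copy of
$\cF(\kappa,\nu)$. Then $\Spec R^{\Gm}$ is integral and dominates $C$. It has a
fibre of dimension at least $N$, because the fixed locus embeds in the quotient.
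So $\dim R^{\Gm}=\dim R$, and $\Gm$ acts trivially on $\cY$. Thus
$\cY=C\times\cF(\kappa,\nu)$.

Each of the two cycles to be compared is the Gysin pullback of $[\cZ_{\Fb}]$ to a
point of $C$. By what we have just shown, the multiplicity of $\cF(\kappa,\nu)$
in either is the multiplicity of $C\times\cF(\kappa,\nu)$ in $[\cZ_{\Fb}]$.
\end{proof}

\subsection{The cyclotomic degeneration}\label{subsec:cyc}
The matrix $Y^{\cyc}_s$ is the horizontal basis for the connection
$c\,\varphi([s])$. Modulo $p$, this connection corresponds to the action of
$\gamma_s=t^{-s}\circ\gamma\circ t^s$ on column vectors.

\begin{lem}\label{lem:cyc}
Let $s\in\Z^n$, and let $M$ be a lattice over $\Fb$ satisfying
\eqref{eq:window}. Suppose that $M$ is stable under $(\gamma_s-1)/\hbar$, and
that this operator has distinct eigenvalues on $M/zM$. Then $M\in\cG(s,1)$.
\end{lem}

\begin{proof}
Write $t^sM=yz^\mu\Lambda$ with $y\in U(\Fb((z)))$. The eigenvalues in question
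are the $\mu_a$ modulo $p$, and stability says that
$(y^{-1}\gamma(y))_{ab}\in z^{\mu_a-\mu_b+1}\Fb[[z]]$ for $a<b$.

We first show that $y$ can be chosen in $U(\Fb((t)))$. Suppose inductively that
$y=y'y''$, where $y'\in U(\Fb((t)))$ and $y''_{ab}=0$ for $0<b-a<r$. Take
$b-a=r$, and put $\alpha=\mu_a-\mu_b$, which is prime to $p$. Write
$y''_{ab}=\beta_0+\beta_1$, where $\beta_0\in\Fb((t))$ and $\beta_1$ involves
only exponents prime to $p$. Since $\gamma$ preserves $\Fb((t))$, we have
\[
(\gamma-1)\beta_1\in\Fb((t))+z^{\alpha+1}\Fb[[z]].
\]
Suppose that $\beta_1$ is non-zero, of order $i$. If $i\not\equiv-1\pmod p$, then
$(\gamma-1)\beta_1$ has order $i+1$, which is prime to $p$, so $i\ge\alpha$. If
$i\equiv-1$, then up to a scalar $\beta_1=z^{i+1}(z^{-1}+O(z))$.
Lemma~\ref{lem:hbar} gives $(\gamma-1)\beta_1=z^{i+1}(1-z+O(z^2))$. Hence
$i+1\ge\alpha$, and equality is impossible modulo $p$. In both cases $\beta_1$ is
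divisible by $z^\alpha$, so it can be removed by multiplying $y$ on the right by
an element of the stabiliser of $z^\mu\Lambda$. Absorbing $\beta_0$ into $y'$
completes the induction.

Thus $M$ is graded, with distinct degrees, and each $M^{(i)}$ is stable under
$\gamma_s$. By \eqref{eq:window}, $M^{(i)}$ lies between $t^{r+m}\Fb[[t]]^n$ and
$t^r\Fb[[t]]^n$ for some $r$. On the quotient of these two lattices
$(\gamma_s-1)^m=0$, and $m<p$. So $\log\gamma_s$ is defined there, and it
preserves the image of $M^{(i)}$. To compute it, lift the series
$\gamma(t)=t-t^2+\cdots$ to one of the same shape over $\Zp$. The logarithm of
the resulting automorphism of $\Qp((t))$ is a derivation $\xi\,t\,d/dt$, where
$\xi=-t+\cdots$ is integral modulo $t^m$. Reducing modulo $p$, we find that
$\log\gamma_s=\xi\cdot(t\,d/dt+s)$ on our quotient. Since $\xi/t$ is a unit,
$M^{(i)}$ is stable under $t(t\,d/dt+s)$.
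\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
By Lemmas~\ref{lem:char0} and~\ref{lem:cyc}, the cycle $Z(Y_s^{\cyc})$ is
supported on $\cG(s,1)$. So is $Z(Y_{s,1})$, and the two are equal by
Lemmas~\ref{lem:class} and~\ref{lem:inject}. Lemma~\ref{lem:constant} lets us
replace $(s,1)$ by $(-\chi^p,0)$. Finally
$Y_\chi\equiv\AH(\chi z)^{-1}Y_{-\chi^p,0}\pmod{z^{p^2}}$, and $\AH(\chi z)$ is
integral.
\end{proof}

\section{The Bethe algebra in characteristic \texorpdfstring{$p$}{p}}
\label{sec:Bethe}

We now show that the multiplicity in Proposition~\ref{prop:compare} is
$\dim V_\lambda\langle d\rangle$, where $d=\kappa+p\nu$.
Subsection~\ref{subsec:det} produces equations satisfied by every eigenvalue of
$\cD_\chi$ modulo $p$. In Subsection~\ref{subsec:limit} we use them to control
the Gelfand--Tsetlin limit, and in Subsection~\ref{subsec:slice} we compute the
multiplicity on a slice.

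Both numbers vanish unless $|d|=|\lambda|$ and $\ell$ is a permutation of $h$
modulo $p$, so we assume this. Multiplying all lattices by a power of $z$ changes
neither number. We may therefore assume that $\kappa_n=0$, so that $0\le h_a<p$,
and that $\lambda$ and $\nu$ have non-negative entries. Every $\chi\in\Fb^n$ has
a lift to $\Zbr^n$ to which Theorem~\ref{thm:MTV} applies, both for $(\lambda,d)$
and for $(\kappa,\kappa)$. We always use such a lift.

\subsection{A determinant}\label{subsec:det}
Let $R$ be an $\F_p$-algebra, and let $D=D(\vartheta)$ be a polynomial in
$\vartheta$ with coefficients in $R[[z]]$. The operator $D(\vartheta+u)$ acts
linearly on $R[[u,z]]$, which is free over $R[[u,t]]$ with basis
$1,z,\dots,z^{p-1}$. Let $\Delta_D\in R[[u,t]]$ be its determinant. This is a
form of the characteristic polynomial of the $p$-curvature; compare \cite{BCS}.

\begin{lem}\label{lem:det}
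Let $R$ be a field and let $\chi_1,\dots,\chi_n\in R$ be distinct. If there are
non-zero $v_a\in R[[z]]$ with $D(\vartheta+\chi_az)v_a=0$, then
$\Delta_D\in(u,t)^n$.
\end{lem}

\begin{proof}
Put $u_a=-\sum_{i\ge1}(\chi_az)^{p^i}\in tR[[t]]$. We have
$(\vartheta+u_a)\circ\AH(\chi_az)=\AH(\chi_az)\circ(\vartheta+\chi_az)$, so
$D(\vartheta+u_a)$ kills $\AH(\chi_az)v_a$. Hence $\Delta_D$ is divisible by the
$n$ distinct primes $u-u_a$.
\end{proof}

Suppose now that $D\equiv\prod_a(\vartheta-h_a)\pmod z$. At $u=t=0$ the matrix of
$D$ is lower triangular, and its diagonal entries are units except at the
$z^{h_a}$, where they vanish. Take the Schur complement of the block formed by
the other $p-n$ basis vectors. This is a matrix $\Xi_D\in M_n(R[[u,t]])$, and
$\Delta_D$ is a unit times $\det\Xi_D$. The matrix $y_D=\Xi_D(0,0)$ is strictly
lower triangular. Over a field, it is zero if and only if the kernel of $D$ on
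$R[z]/z^p$ has dimension $n$.

This applies to $D_{\chi,\kappa}$, for $\chi\in\Fb^n$. By Theorem~\ref{thm:MTV}
for $(\kappa,\kappa)$, its lift has solutions of orders $h_1,\dots,h_n<p$. The
dimension of a kernel cannot drop on reduction, so
\begin{equation}\label{eq:Xi}
\Xi_{D_{\chi,\kappa}}\equiv u\,\Xi_1+t\,\Xi_2\pmod{(u,t)^2}
\end{equation}
for some matrices $\Xi_1,\Xi_2$ depending on $\chi$.

\subsection{The Gelfand--Tsetlin limit}\label{subsec:limit}

\begin{prop}\label{prop:limit}
The following hold for $\chi$ in a dense open subset of $\Fb^n$.
\begin{enumerate}
\item The generalised eigenspace of $\cD_\chi$ on $(V_\lambda)_d$ with eigenvalue
$D_{\chi,\kappa}$ has the same dimension as $V_\lambda\langle d\rangle$.
\item If $y\ne0$ is strictly lower triangular, then
$\det(y+u\Xi_1+t\Xi_2)\notin(u,t)^n$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider scalar operators $D(P)$ of the shape \eqref{eq:P}, with
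$P_n=\prod_a(\vartheta-h_a)$ and with the leading coefficients of the $P_r$ as
there. The remaining coefficients of $P_1,\dots,P_{n-1}$ are coordinates on
$\A^N$. The operator $D_{\chi,\kappa}$ defines a point $P^\kappa(q)$, polynomial
in $q$.

\emph{The equations.} A term of $\Delta_{D(P)}$ corresponds to a permutation
$i\mapsto i+b_i$ of $\Z/p\Z$ with $0\le b_i\le n$. It contributes to the
coefficient of $t^{n-r}$ when $\sum b_i=p(n-r)$, and it then carries the factor
\[
\prod_i\chi_{n-b_i+1}\cdots\chi_n=(\chi_{r+1}\cdots\chi_n)^p\prod_aq_a^{\,i_a},
\]
where
\[
i_a=\sum_i\max(0,a-n+b_i)-p\max(0,a-r).
\]
By convexity $i_a\ge0$. For $0<r<n$ we have $i_r=0$ only if every $b_i$ equals
$n-r$. Thus the coefficient of $t^{n-r}$ is
$\pm(\chi_{r+1}\cdots\chi_n)^p\Delta_r(u)$, where $\Delta_r$ is a polynomial in
$q,P,u$ and
\[
\Delta_r(u)|_{q=0}=\prod_{i\in\F_p}P_r(u+i).
\]
For $0\le i<r<n$ let $H_{r,i}$ be the coefficient of $u^i$ in $\Delta_r$. These
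are $N$ functions of $(q,P)$.

They vanish at every eigenvalue of $(P_r)$ on $(V_\lambda)_d$. It is enough to
check this when the $\chi_a\in\Fb$ are distinct and non-zero. Every eigenvalue is
then the reduction of one in characteristic zero. Take the polynomials $v_a$ of
Theorem~\ref{thm:MTV}, scale them to be integral with non-zero reduction, and
apply Lemma~\ref{lem:det}.

\emph{The length at $q=0$.} The polynomial $P^\kappa_r(0)$ has $r$ distinct roots
in $\F_p$, and their displacements $\delta_1,\dots,\delta_r$ are formal
coordinates. Up to a unit, $\Delta_r(u)|_{q=0}$ is $\prod_a(u-\delta_a)$. So the
$H_{r,i}$ generate the ideal of the elementary symmetric functions of the
$\delta_a$, which has colength $r!$. It follows that the completed local ring $Q$
of $\{H=0\}$ at $(0,P^\kappa(0))$ is a complete intersection, finite and flat
over $\Fb[[q]]$ of rank $\prod_{r<n}r!$.

\emph{The length at the generic point.} Let $\mathfrak m$ be the ideal of
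$P^\kappa(q)$ in $\A^N$, for generic $\chi$. By \eqref{eq:Xi} the entries of
$\Xi_{D(P)}$ lie in $(u,t,\mathfrak m)$, so $H_{r,i}\in\mathfrak m^{r-i}$. The
local length of $N$ hypersurfaces at an isolated point of their intersection is
at least the product of their multiplicities, with equality only if their
projectivised tangent cones have no common point \cite[\S12.4]{Ful}. But
\[
\prod_{0\le i<r<n}(r-i)=\prod_{r<n}r!
\]
is already the rank of $Q$. We conclude that the generic fibre of $\Spec Q$ is
supported at $P^\kappa(q)$, and that the parts of degree $r-i$ of the $H_{r,i}$
have no non-trivial common zero there.

\emph{Conclusion.} Decompose $(V_\lambda)_d\otimes\Fb[[q]]$ according to the
eigenvalues of the $P_r$ at $q=0$. The summand lifting
$V_\lambda\langle d\rangle$ is supported on $\Spec Q$, so its only eigenvalue at
the generic point is $P^\kappa(q)$. The other summands do not have this
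eigenvalue. This proves~(1).

Let $\dot y$ be the differential of $P\mapsto y_{D(P)}$ at $P^\kappa(q)$. The
part of degree $n$ of $\Delta_{D(P)}$ is a non-zero multiple of
$\det(\dot y(\dot P)+u\Xi_1+t\Xi_2)$. We have shown that, for general $\chi$,
this is not in $(u,t)^n$ for any tangent vector $\dot P\ne0$. In particular
$\dot y$ is injective. Its source and target both have dimension $N$, so it is
surjective, and (2) follows.
\end{proof}

\subsection{A transversal slice}\label{subsec:slice}
Fix $\chi$ as in Proposition~\ref{prop:limit}, with distinct entries, together
with a lift. Put $\nabla_\chi=\vartheta+\chi z$. Every lattice $M$ on
$\cZ(Y_\chi)$ is stable under $\nabla_\chi$, which has eigenvalues $\ell_a$ on
$M/zM$.

\begin{df}
Let $\A^{|d|}$ be the space of tuples $v$ of monic polynomials of degrees $d_a$.
Let $\cI_{\lambda,d}\subset\cZ(Y_\chi)\times\A^{|d|}$ be the closed subscheme of
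pairs $(M,v)$ with $v\in M$.
\end{df}

As $\Lambda/M$ is locally free of rank $|\ell|=|d|+N$, this subscheme is locally
cut out by $|d|+N$ equations. Put $\Wr(v)=\det((\partial+\chi)^iv)_{0\le i<n}$.
This is a polynomial of degree $|d|$ whose leading coefficient is the Vandermonde
determinant of $\chi$, a unit. On $\cI_{\lambda,d}$, the determinant $z^N\Wr(v)$
of the vectors $\nabla_\chi^iv\in M$ is divisible by $z^{|\ell|}$. Hence $\Wr(v)$
is a monomial, and these vectors form a basis of $M$. So $v$ determines $M$, and
the generic fibre of $\cI_{\lambda,d}$ is the reduced scheme
$\Omega_{\lambda,d}$.

\begin{lem}\label{lem:integral}
Every geometric point $v$ of $\Omega_{\lambda,d}$ has integral coefficients.
\end{lem}

\begin{proof}
Choose scalars $\alpha_a$ such that $v'_a=\alpha_av_a$ is integral with non-zero
reduction. The $\alpha_a$ are integral, as $v_a$ is monic. The $\Fb(z)$-span of
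the vectors $(\partial+\chi)^i\overline{v}{}'$ is stable under
$(\partial+\chi)^p=\chi^p$. It is therefore a coordinate subspace, and so is
everything. Thus $\Wr(\overline{v}{}')\ne0$. Since $\Wr(v')$ is a unit times
$z^{|d|}\prod\alpha_a$, the $\alpha_a$ are units.
\end{proof}

\begin{lem}\label{lem:point}
The special fibre of $\cI_{\kappa,\kappa}$ is a single reduced point $(M^0,v^0)$.
\end{lem}

\begin{proof}
It is non-empty by Theorem~\ref{thm:MTV} and Lemma~\ref{lem:integral}. For
$\lambda=\kappa$ the scheme $\cZ(Y_\chi)=\AH(\chi z)^{-1}Gz^h\Lambda$ is smooth,
with special fibre $\cF_\chi(\kappa,0)$. Let $(M,v)$ be a point with values in
any $\Fb$-algebra. Then $\bigwedge^rM$ is divisible by
$z^{h_{n-r+1}+\dots+h_n}$. Comparing degrees as above, the Wronskian of the last
$r$ entries of $v$ is a prescribed monomial, for every $r$. This Wronskian is an
injective function of $v_{n-r+1}$ when the later entries are fixed, since it
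multiplies the leading coefficient by a unit. By induction on $r$, the point is
unique.
\end{proof}

Note that $D_{\chi,\kappa}(\nabla_\chi)v^0=0$, and that $t^\nu$ commutes with
$\nabla_\chi$ in characteristic $p$.

\begin{lem}\label{lem:stable}
In a neighbourhood of $t^\nu M^0$, the special fibre of $\cZ(Y_\chi)$ is
supported on $\cF_\chi(\kappa,\nu)$.
\end{lem}

\begin{proof}
Let $M$ be an $\Fb[[\tau]]$-point of the special fibre which reduces to
$t^\nu M^0$. Lift $t^\nu v^0$ to $v\in M$. The vectors $\nabla_\chi^iv$, for
$0\le i<n$, form a basis of $M$. So $D(\nabla_\chi)v=0$ for a unique monic
operator $D$ of order $n$. We have $D\equiv D_{\chi,\kappa}\pmod\tau$ and
$D\equiv\prod_a(\vartheta-h_a)\pmod z$. By Lemma~\ref{lem:det},
$\det\Xi_D\in(u,t)^n$.

Suppose that $y_D\ne0$, and write $y_D=\tau^i(y+O(\tau))$ with $y\ne0$ and
$i\ge1$. Then
\[
\tau^{-i}\,\Xi_D(\tau^iu,\tau^it)\equiv y+u\Xi_1+t\Xi_2\pmod\tau,
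\]
which contradicts Proposition~\ref{prop:limit}(2). So $y_D=0$.

Now work over $\Fb((\tau))$. There are series $\psi_a=z^{h_a}+\cdots$ with
$D\psi_a\equiv0\pmod{z^p}$. The linear map sending $\nabla_\chi^iv$ to
$(\vartheta^i\psi_a)_a$, for $0\le i<n$, identifies $M$ with $z^h\Lambda$. It
carries $\nabla_\chi$ to $\vartheta$, up to a linear error with values in
$z^p\Lambda$. Let $M'\supset M$ be the lattice corresponding to $\Lambda$. Since
$h_1<p$, we have $\nabla_\chi M'\subset zM'$. So $M'$ is stable under
$\partial+\chi$, and hence under $\chi^p$. The second condition makes $M'$ a
diagonal lattice, and the first then gives $M'=t^{\nu'}\Lambda$ for some $\nu'$.

Conjugation by $\AH(\chi z)$ turns $\nabla_\chi$ into $\vartheta$ modulo $z^p$.
Thus $t^{-\nu'}\AH(\chi z)M$ is a $\vartheta$-stable lattice of position $h$. As
$0\le h_a<p$, it is graded by the exponent of $z$. This says that $M$ lies on
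$\cF_\chi(\kappa,\nu')$. These varieties are closed and pairwise disjoint, so
$\nu'=\nu$.
\end{proof}

\begin{thm}\label{thm:frozen}
Let $\kappa$ be $1$-deep, let $\nu\in\Z^n$, and let $(s,1)$ be non-resonant. The
multiplicity of $\cF(\kappa,\nu)$ in $Z(Y_s^{\cyc})$ is
$\dim V_\lambda\langle\kappa+p\nu\rangle$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:compare} we may compute the multiplicity of
$\cF_\chi(\kappa,\nu)$ in $Z(Y_\chi)$ instead. On
$\cF_\chi(\kappa,\nu)\times\A^{|d|}$, the condition $v\in M$ forces $v=t^\nu v'$
with $v'_a$ monic of degree $\kappa_a$. By Lemma~\ref{lem:point}, the equations
of $\cI_{\lambda,d}$ therefore cut out the reduced point $(t^\nu M^0,t^\nu v^0)$
on this variety. By Lemma~\ref{lem:stable} no other component passes through that
point. So the multiplicity is the number of geometric points $v$ of
$\Omega_{\lambda,d}$ with $\overline v=t^\nu v^0$.

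We claim that these are exactly the $v$ whose eigenvalue reduces to
$D_{\chi,\kappa}$. If $\overline v=t^\nu v^0$ this is clear, since a cyclic
vector is killed by only one monic operator of order $n$. Conversely, suppose
that $D_{\chi,\kappa}(\nabla_\chi)\overline v=0$. Then $v^0\mapsto\overline v$
extends to a horizontal endomorphism of $(\Fb(z)^n,\partial+\chi)$. It commutes
with $\chi^p$, so it is diagonal, with entries $\beta_a\in\Fb(t)$. A pole of
$\beta_a$ would have order at least $p>\deg v^0_a$, so $\beta_a$ is a polynomial.
Comparing Wronskians shows that $\prod\beta_a$ is a monomial. Hence
$\beta_a=t^{\nu_a}$, proving the claim.

By Theorem~\ref{thm:MTV}, the number of such $v$ is the dimension of the
generalised eigenspace in Proposition~\ref{prop:limit}(1).
\end{proof}

\section{Multiplicities in crystalline moduli stacks}\label{sec:Galois}

Weights are once again $f$-tuples. We fix a $4m$-deep $\kappa$ and a dominant
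$\lambda$ with $\|\lambda\|\le m(p-1)$. In Subsection~\ref{subsec:FL} we
parametrise $\cX_\kappa$ and list the possible reductions of Wach modules at its
points. Subsection~\ref{subsec:rings} computes the contribution of each to the
deformation ring. The results of the introduction are deduced in
Subsections~\ref{subsec:main} and~\ref{subsec:four}.

\subsection{Fontaine--Laffaille components}\label{subsec:FL}
For $g=(g_j)\in G(R)^f$, put $X_j=g_jz^{h_j}$. Equation~\eqref{eq:Wach} becomes
\[
A_j=[h_j]+c\,z^{-h_j}g_j^{-1}\varphi(A_{j-1})\,g_j\,\gamma(z^{h_j}).
\]
The last term is divisible by $z^{4m-1}$ and is a contracting function of
$A_{j-1}$. So there is a unique solution, and it defines a Wach module $M(g)$.
For $g\in G(\Fb)^f$ let $\rhobar_g$ be the corresponding representation.

\begin{lem}\label{lem:FL}
The $\Fb$-points of $\cX^\kappa$ are the $\rhobar_g$. The special fibre of
$\cX^\kappa$ is supported on a single irreducible component $\cX_\kappa$ of the
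reduced Emerton--Gee stack, and $g\mapsto\rhobar_g$ is a dominant morphism
$G^f\to\cX_\kappa$.
\end{lem}

\begin{proof}
Lifting $g$ gives a crystalline lift of $\rhobar_g$ with Hodge--Tate weights
$h_j$. Conversely, consider the Wach module of a crystalline lattice with these
weights. In any bases we have $X_j=g_jz^{h_j}\beta_j$, with $g_j\in G(\cO)$ and
$\beta_j\in G(\cO[[z]])$. This follows from Lemma~\ref{lem:char0}, in which
$Y\equiv1\pmod{z^{p-1}}$, and from the properness of the flag variety.

Reduce modulo $\varpi$, having chosen the bases so that $A_j\equiv[h_j]$ modulo
$(\varpi,z^m)$ (Lemma~\ref{lem:gauge}). Then $\beta_j$ stabilises $[h_j]$ modulo
$z^m$. After absorbing an element of $T$ into $g_j$, we have
$\beta_j\equiv1\pmod{z^m}$. The equations
\[
\beta'_j=\beta_j^{-1}(g_jz^{h_j})^{-1}\varphi(\beta'_{j-1})\,g_jz^{h_j}
\]
can be solved by contraction in $1+z^mM_n(\F[[z]])$. Changing the bases by the
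$\beta'_j$ turns our module into $M(g)$.

Thus $\cX^\kappa_\F$ is irreducible. It has dimension $fN$, which is the
dimension of the reduced Emerton--Gee stack \cite[Thms.~4.8.14, 6.5.1]{EG}.
\end{proof}

Let $g\in G(\F)^f$ and $\nu\in(\Z^n)^f$ with $\|\nu\|\le m$. Multiplying the
basis of $M(g)_j$ by $z^{\nu_j}$ gives another Wach module
$M^\nu\subset M(g)[1/z]$, with
\begin{equation}\label{eq:Mnu}
X_j=t^{-\nu_{j-1}}g_jz^{h_j+\nu_j},\qquad A_j\equiv[h_j+\nu_j]\pmod{z^m}.
\end{equation}
Call $\nu$ \emph{admissible} if moreover, for every $j$, the tuple $\ell_j$ is a
permutation of $h_j+\nu_j$ modulo $p$ and
$|\lambda_j|=|\kappa_j+\nu_j-p\nu_{j-1}|$. There are finitely many admissible
$\nu$.

\begin{lem}\label{lem:lattices}
The Wach module of a crystalline lift of $\rhobar_g$ with Hodge--Tate weights
$\ell_j$ reduces to $M^\nu$ for an admissible $\nu$.
\end{lem}

\begin{proof}
Let $M\subset M(g)[1/z]$ be the reduction, and let $r$ be the largest of the
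distances from $M_j$ to $M(g)_j$. Frobenius pullback multiplies distances by $p$.
The triangle inequality gives $pr\le(mp-1)+r+(p-4m)$, so $r\le m$.

Thus $M_j$ corresponds to a $\nabla$-stable submodule of
$z^iM(g)_j/z^{i+m}M(g)_j$ for some $i$. This quotient is the direct sum of $n$
cyclic $\nabla$-stable submodules. By the depth of $\kappa$, no two of them share
an eigenvalue of $\nabla$. So $M_j$ is diagonal, and $M=M^\nu$ with
$\|\nu\|\le m$. Admissibility follows by comparing the eigenvalues of $\nabla$
modulo $z$ (Lemma~\ref{lem:char0}) and the determinants of the $X_j$.
\end{proof}

\subsection{Deformation rings}\label{subsec:rings}
Fix an admissible $\nu$. Let $s_j$ be the permutation of $\ell_j$ that is
congruent to $h_j+\nu_j$. Since $\kappa+\nu$ is $3m$-deep, $(s_j,1)$ is
non-resonant. Let $Z_j$ be the cycle $Z(Y^{\cyc}_{s_{j-1}})$ for the weight
$\ell_j$. The lattice $X_j\Lambda$ of \eqref{eq:Mnu} lies on
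$\cF_j=\cF(\kappa_j+\nu_j,-\nu_{j-1})$.

\begin{df}
We say that $g$ is \emph{general} if, for all $\lambda$, $\nu$ and $j$ as above,
the lattice $X_j\Lambda$ lies on no component of $Z_j$ other than $\cF_j$.
\end{df}

Up to multiplication by powers of $z$ there are only finitely many pairs
$(Z_j,\cF_j)$. So the general $g$ form a dense open subset of $G^f$.

We now describe Wach modules by a scheme of finite type. Let
$I\subset\cO[[z]]$ be the ideal generated by $(xz)^{m+1}$. Then
\begin{equation}\label{eq:I}
\varphi(I)\subset z^{mp}I,\qquad\varphi(xI)\subset z^{mp}xI,\qquad
\theta(xI)\subset I .
\end{equation}
Let $\cB_j$ be the $\cO$-scheme of matrices $A$ modulo $I$ such that $A(0)$ has
the same characteristic polynomial as $[\ell_j](0)$. It is smooth, because the
roots are distinct modulo $\varpi$. Over the generic fibre of $\cB_{j-1}$, the
lattices of position $\ell_j$ stable under the connection $c\,\varphi(A)$ form a
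family of flag varieties, by Lemma~\ref{lem:char0}. Let
$\cS_j\subset\cB_{j-1}\times\Gr$ be its closure.

Let $\widetilde\cS_j\to\cS_j$ be the smooth scheme of bases of $M/xIM$, where $M$
is the universal lattice. By \eqref{eq:I}, the matrix of the connection in such a
basis is well defined modulo $I$, and this gives a morphism
$\widetilde\cS_j\to\cB_j$. So $\cP=\prod_j\widetilde\cS_j$ has two morphisms to
$\prod_j\cB_j$. Let $\cW\subset\cP$ be their equaliser.

Say that a Wach module is \emph{of type $\lambda$} if $(A_{j-1},X_j\Lambda)$ is a
point of $\cS_j$ for every $j$. This does not depend on the bases, since the
generic fibre of $\cS_j$, and so $\cS_j$ itself, is stable under change of basis.
Let $R_{\rhobar}$ be the universal lifting ring of $\rhobar=\rhobar_g$.

\begin{lem}\label{lem:quotient}
The functor of lifts of $\rhobar$, together with a Wach module of type $\lambda$
lifting $M^\nu$, is pro-represented by a quotient $R_\nu$ of $R_{\rhobar}$ (zero
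if the functor is empty). We have $R^\lambda_{\rhobar}[1/p]=\prod_\nu R_\nu[1/p]$,
the product being over admissible $\nu$.
\end{lem}

\begin{proof}
The functor commutes with fibre products of Artinian rings along surjections. For
the first claim it is therefore enough to show that a Wach module of type
$\lambda$ of the form $(1+\varepsilon\beta_j)M^\nu_j$, in the trivial deformation
over $\F[\varepsilon]$, has integral $\beta_j$. Let $r>0$ be the largest order of
a pole of a $\beta_j$. The inclusions \eqref{eq:window} give $pr\le mp-1+r$, so
$r\le m$. Stability under $\nabla$ says that the coefficient $\beta$ of $z^{-r}$
in $\beta_j$ satisfies $s_j\beta-\beta s_j=r\beta$. By non-resonance $\beta=0$, a
contradiction.

A homomorphism from $R_\nu$ to a finite local $E$-algebra factors through a
finite flat $\cO$-algebra, over which we obtain a Wach module. So it defines a
crystalline representation with Hodge--Tate weights $\ell_j$. By \cite{Kis},
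$R_\nu[1/p]$ is then a quotient of the reduced ring $R^\lambda_{\rhobar}[1/p]$.
Conversely, the unique Wach module attached to a closed point of
$R^\lambda_{\rhobar}[1/p]$ is of type $\lambda$. By Lemma~\ref{lem:lattices} the
point lies on exactly one $\Spec R_\nu$. The second claim follows.
\end{proof}

\begin{lem}\label{lem:model}
Suppose that $M^\nu$ is of type $\lambda$. Then a power series ring over $R_\nu$
is isomorphic to a power series ring over the completed local ring of $\cW$ at
$M^\nu$.
\end{lem}

\begin{proof}
Take an Artinian point of $\cW$ centred at $M^\nu$, and lift its bases to actual
bases $X_j$ of the lattices. By \eqref{eq:window} and \eqref{eq:I}, the right
side of \eqref{eq:Wach} is a contraction on the set of tuples $(A_j)$ with the
given reduction modulo $I$. Its fixed point is a Wach module of type $\lambda$.
Other lifts have the form $X_j\beta_j$ with $\beta_j\equiv1\pmod{xI}$. They give
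a Wach module that is isomorphic to the first by a unique isomorphism congruent
to $1$ modulo $xI$, namely the solution of the contracting system
$\beta'_j=\beta_j^{-1}X_j^{-1}\varphi(\beta'_{j-1})X_j$.

So the completion of $\cW$ classifies deformations of $M^\nu$ of type $\lambda$
with bases modulo $xI$. The functor which records both these bases and a basis of
the Galois representation is formally smooth over each of the two rings.
\end{proof}

\begin{prop}\label{prop:contribution}
Let $g$ be general, and let $R'_\nu$ be the maximal $\cO$-flat quotient of
$R_\nu$. Then
\[
e(R'_\nu/\varpi)=\prod_j\dim V_{\lambda_j}\langle\kappa_j+\nu_j-p\nu_{j-1}\rangle .
\]
\end{prop}

\begin{proof}
Write $e_j$ for the $j$th factor. By Theorem~\ref{thm:frozen} it is the
multiplicity of $\cF_j$ in $Z_j$.

We begin with the special fibre of $\cS_j$. Let $\cB'$ be the variety of pairs
$(A,\beta)\in\cB_{j-1,\F}\times H$ with $\beta*A\equiv[s_{j-1}]\pmod{z^m}$. By
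Lemma~\ref{lem:gauge} it is a $T$-torsor over $\cB_{j-1,\F}$, and it is smooth
and geometrically irreducible. Pull $\cS_{j,\F}$ back to $\cB'$, and apply
$\varphi(\beta)^{-1}$ to the lattice. The connection becomes congruent to
$c\,\varphi([s_{j-1}])$ modulo $z^{mp}$. By Lemma~\ref{lem:cyc}, we obtain a
subscheme supported on $\cB'\times\cG(s_{j-1},1)$. It has pure dimension
$\dim\cB'+N$, so by Lemma~\ref{lem:inject} its cycle is $[\cB']\times Z$ for some
cycle $Z$. Restricting to the point $[s_{j-1}]\in\cB_{j-1}(\cO)$ shows that
$Z=Z_j$.

Since $g$ is general, $M^\nu$ is of type $\lambda$ if and only if all the $e_j$
are non-zero, and we may assume that this is so. Near $M^\nu$, the scheme
$\cP_\F^{\red}$ is then smooth, and $[\cP_\F]=(\prod e_j)[\cP_\F^{\red}]$.
Moreover the conditions defining $\cP_\F^{\red}$ involve the $A_j$ only modulo
$z^m$.

We claim that the equations \eqref{eq:Wach} of $\cW$ are transversal on
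$\cP_\F^{\red}$. That is, the difference of the differentials of the two
morphisms to $\prod\cB_{j,\F}$ is surjective. Varying the basis $X_j$, with all
lattices and all $A_j$ fixed, changes only the right side of the $j$th equation.
By Lemma~\ref{lem:gauge} this produces every tangent vector modulo $z^m$. Next
fix the $X_j$, and vary the $A_j$ by matrices $\dot A_j$ divisible by $z^m$. We
remain on $\cP_\F^{\red}$, and the equations change by
\[
\dot A_j-X_j^{-1}c\,\varphi(\dot A_{j-1})\,\gamma(X_j).
\]
If $\dot A_{j-1}$ has order $i\ge m$, the second term has order at least
$p(i-m+1)>i$. So this map is unipotent on the tuples divisible by $z^m$, and the
claim follows.

In particular $\cW_\F$ has the expected dimension near $M^\nu$. The components of
$\cW_E$ whose closures pass through this point therefore have the expected
dimension as well. As $\cP_E$ is smooth, the Gysin pullback of $[\cP_E]$ along
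the diagonal of $\prod\cB_j$ is $[\cW_E]$ there. Specialising, the special fibre
of the closure of $\cW_E$ has cycle $(\prod e_j)[\cW_\F^{\red}]$, with
$\cW_\F^{\red}$ smooth. Its Hilbert--Samuel multiplicity is $\prod e_j$, and we
conclude by Lemma~\ref{lem:model}.
\end{proof}

\subsection{The multiplicity formula}\label{subsec:main}

\begin{thm}\label{thm:local}
For general $g$ and $\rhobar=\rhobar_g$ we have
\[
e(R^\lambda_{\rhobar}/\varpi)=\dim\Hom_{T(k)}(\kappa,V_\lambda^\natural)
=\sum_\sigma\,[V_\lambda:\sigma]\dim\Hom_{T(k)}(\kappa,\sigma^\natural).
\]
\end{thm}

\begin{proof}
The ring $R^\lambda_{\rhobar}$ is equidimensional \cite{Kis}. By
Lemma~\ref{lem:quotient}, the left side is the sum over admissible $\nu$ of the
products in Proposition~\ref{prop:contribution}. For any other $\nu$ with
$\|\nu\|\le m$ the product vanishes, as one sees from the action of $C_n$ and of
the centre. The two equalities are now Lemma~\ref{alem:sum} and
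Proposition~\ref{aprop:restrict}.
\end{proof}

The image of the set of general $g$ is constructible and dense in $\cX_\kappa$,
so it contains a dense open substack $\cU$. Together with
Lemma~\ref{lem:patterns}, this proves parts (1) and~(2) of
Theorem~\ref{thm:main}.

\begin{thm}\label{thm:cycles}
For every Serre weight $\sigma$, the coefficient of $\cX_\kappa$ in $Z_\sigma$ is
$\dim\Hom_{T(k)}(\kappa,\sigma^\natural)$.
\end{thm}

\begin{proof}
Choose $\rhobar\in\cU(\Fb)$ at which the reduced Emerton--Gee stack is smooth.
The ring $R^\lambda_{\rhobar}$ is versal for $\cX^\lambda$ at $\rhobar$, so
$e(R^\lambda_{\rhobar}/\varpi)$ is the coefficient of $\cX_\kappa$ in
$[\cX^\lambda_\F]$; see \cite[\S8.3]{EG}. Every restricted $\lambda$ satisfies
$\|\lambda\|\le(n-1)(p-1)$. Hence, by Theorem~\ref{thm:local}, the integers in
the statement solve the equations \eqref{eq:BM} that define the coefficients.
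\end{proof}

\subsection{Extra weights}\label{subsec:four}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) We first work with a single factor $\GL_4$ and a $1$-deep $\kappa$, and we
compute $L(\lambda)\langle\kappa+p\nu\rangle$ for restricted $\lambda$ and all
$\nu$. The entries of the relevant patterns have the form $h_a+pi$. Encode such
an entry by the integer $5-a+4i$, which preserves the order. We must count the
patterns whose rows, from the bottom, have residues $\{0\}$, $\{0,3\}$,
$\{0,3,2\}$ and $\{0,3,2,1\}$ modulo $4$.

Up to twisting by $\det^p$, the restricted top rows are obtained by adding
$i\in\{0,1,2,3\}$ to each entry of one of the first six rows below. The last two
rows are the non-restricted weights that occur in their Weyl modules. The table
gives the numbers of patterns.
\[
\begin{array}{c|c|cccc}
&\text{top row}&i=0&i=1&i=2&i=3\\\hline
\mathsf a&(4,3,2,1)&1&0&0&0\\
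\mathsf b&(5,3,2,0)&1&0&0&0\\
\mathsf c&(6,3,1,0)&0&0&0&0\\
\mathsf c'&(5,4,2,-1)&0&0&0&0\\
\mathsf d&(6,4,1,-1)&1&0&0&0\\
\mathsf e&(7,4,1,-2)&1&4&0&4\\
\mathsf f&(7,2,1,0)&0&4&0&0\\
\mathsf f'&(5,4,3,-2)&0&0&0&4
\end{array}
\]
To check it, note that the only rows of length three that occur and can be
completed are $(4,3,2)$, $(6,3,0)$, $(8,7,6)$ and $(10,7,4)$, with one completion
each, and $(8,3,2)$ and $(8,7,2)$, with three each. All the patterns with $i=0$
have $\nu=0$.

The Jantzen sum formula \cite[II.8.19--20]{Jan} shows that these eight Weyl
modules involve only the eight corresponding simple modules. It also shows that
$L(\mathsf a)$ occurs exactly in $V_{\mathsf a},V_{\mathsf b},V_{\mathsf d}$,
that $L(\mathsf f)$ occurs exactly in $V_{\mathsf f},V_{\mathsf e}$, and that
$L(\mathsf f')$ occurs exactly in $V_{\mathsf f'},V_{\mathsf e}$, always with
multiplicity one. So the four columns are
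\[
[V:L(\mathsf a)]+[V:L(\mathsf e)],\qquad[V:L(\mathsf f)],\qquad0,\qquad
[V:L(\mathsf f')].
\]
Up to twisting by $\det^p$, the only restricted simple modules that contribute
are therefore $L(\mathsf a)=L(\kappa)$ and $L(\mathsf e)=L(\kappa^+)$, where
$\kappa^++\eta=(h_2+p,h_1,h_4,h_3-p)$. Each contributes a line, of weight
$\kappa$.

Now apply Lemma~\ref{alem:sum} to a Serre weight. We find that every $\nu_j$ must
be central. After twisting by a character that is trivial on $\GL_4(k)$ we have
$\nu=0$, and (1) follows from Theorem~\ref{thm:cycles}.

(2) Choose $\lfloor n/4\rfloor$ disjoint blocks of four consecutive indices. For
a set $S$ of blocks and a $1$-deep $\kappa\in\Z^n$, let $\mu$ be obtained by
applying $\kappa\mapsto\kappa^+$ in the blocks belonging to $S$. Write
$\mu=\mu^0+p\mu^1$ with $\mu^0$ restricted. We can take $\mu^1=\mu^1(S)$
independent of $\kappa$, and $\|\mu^1\|\le n$. The alcove of $\mu^0$ determines
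the cyclic order of the entries of $\mu+\eta$ modulo $p$, and so it determines
$S$.

Consider the $G_1T$-module $L(\mu^0)\otimes p\mu^1$. Its highest weight vector
generates, under the Levi subalgebra attached to $S$, a subspace killed by the
nilradical of the standard parabolic. On this subspace the row determinants $C_r$
factor according to the blocks. The subspace has the tensor product of the simple
modules of the blocks as a quotient. By (1) and exactness, we get
$L(\mu^0)\langle\kappa-p\mu^1\rangle\ne0$.

Given sets $S_j$, put $\nu_{j-1}=\mu^1(S_j)$, and let $\lambda_j$ be the weight
$\mu^0$ attached to $S_j$ and $\kappa_j+\nu_j$. By Lemma~\ref{alem:sum} and
Theorem~\ref{thm:cycles}, the Serre weight with highest weight $\lambda$ belongs
to $\rhobar$. Different tuples $(S_j)$ give different weights.
\end{proof}

\appendix
\section{Serre weights and Gelfand--Tsetlin subspaces}

Let $\kappa\in(\Z^n)^f$ be $4m$-deep. Call a representation of $G^f$ \emph{small}
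if all of its weights $d$ satisfy $\|d\|\le m(p-1)$, and put
$\Phi(V)=\dim\Hom_{T(k)}(\kappa,V^\natural)$. We show here that for small $V$
this number depends only on the restriction of $V$ to $\GL_n(k)$.

\begin{alem}\label{alem:sum}
If $V=\boxtimes_jV_j$ is small, then
\[
\Phi(V)=\sum_{\nu\in(\Z^n)^f}\ \prod_j\dim V_j\langle\kappa_j+\nu_j-p\nu_{j-1}\rangle,
\]
and the terms with $\|\nu\|>m$ vanish.
\end{alem}

\begin{proof}
A weight $d$ agrees with $\kappa$ on $T(k)$ if and only if
$d_j=\kappa_j+\nu_j-p\nu_{j-1}$ for some $\nu$, which is then unique. If $d$ is a
weight of $V$, then $(p-1)\|\nu\|\le\|d\|+\|\kappa\|<(m+1)(p-1)$.
\end{proof}

\begin{alem}\label{alem:tensor}
Let $V$ and $Q$ be representations of $G$, where the weights $\xi$ of $Q$ satisfy
$\|\xi\|\le m$, and let $Q^{[1]}$ be the Frobenius twist. Let $\mu\in\Z^n$ be
$(m+1)$-deep. Then for all $\nu\in\Z^n$,
\begin{align*}
\dim\,(V\otimes Q^{[1]})\langle\mu+p\nu\rangle
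&=\sum_\xi\dim Q_\xi\cdot\dim V\langle\mu+p(\nu-\xi)\rangle,\\
\dim\,(V\otimes Q)\langle\mu+p\nu\rangle
&=\sum_\xi\dim Q_\xi\cdot\dim V\langle\mu-\xi+p\nu\rangle .
\end{align*}
\end{alem}

\begin{proof}
The first identity holds because $\mathfrak{gl}_n$ acts trivially on $Q^{[1]}$.
For the second, note that the ordering of the integers $\mu_a+\eta_a+pi$ is the
same for all $1$-deep $\mu$. Hence the number $b(w,\alpha,\nu)$ of nested
patterns with top row $w(\mu+\eta)+p\alpha$ and weight $\mu+p\nu$ does not depend
on $\mu$. Here $w\in S_n$ and $\alpha\in\Z^n$, and the number is zero if the top
row is not decreasing.

Let $a_V(\ell)$ be the coefficient of $e^\ell$ in
$\operatorname{ch}(V)\sum_w\operatorname{sgn}(w)e^{w\eta}$. Expanding
$\operatorname{ch}(V)$ in Weyl characters and using Lemma~\ref{lem:patterns}
gives
\[
\dim V\langle\mu+p\nu\rangle
=\sum_{w,\alpha}a_V\bigl(w(\mu+\eta)+p\alpha\bigr)\,b(w,\alpha,\nu).
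\]
Since $\operatorname{ch}(Q)$ is symmetric,
\[
a_{V\otimes Q}\bigl(w(\mu+\eta)+p\alpha\bigr)
=\sum_\xi\dim Q_\xi\cdot a_V\bigl(w(\mu-\xi+\eta)+p\alpha\bigr).
\]
Each $\mu-\xi$ is $1$-deep, and the identity follows.
\end{proof}

\begin{aprop}\label{aprop:restrict}
If $V$ is small, then $\Phi(V)=\sum_\sigma[V:\sigma]\,\Phi(\sigma)$.
\end{aprop}

\begin{proof}
We may assume that $V=\boxtimes_jL(\lambda_j)$, and we induct on
$\sum_j\|\lambda_j\|$. If $\lambda$ is restricted there is nothing to prove.
Otherwise write $\lambda_j=\lambda_j^0+p\lambda_j^1$ with $\lambda_j^0$
restricted. By Steinberg's theorem,
$L(\lambda_j)=L(\lambda^0_j)\otimes L(\lambda^1_j)^{[1]}$. Put
\[
V'=\boxtimes_j\bigl(L(\lambda_j^0)\otimes L(\lambda^1_{j+1})\bigr).
\]
Then $V$ and $V'$ agree on $\GL_n(k)$. The representation $V'$ is small, because
$(n-1)(p-1)+m\le m(p-1)$, and the inductive hypothesis applies to its
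constituents. It remains to see that $\Phi(V)=\Phi(V')$. Consider
\[
\sum_{\|\nu\|,\|\nu'\|\le2m}\ \prod_j\dim L(\lambda^1_{j+1})_{\nu'_j-\nu_j}\cdot
\dim L(\lambda^0_j)\langle\kappa_j+\nu_j-p\nu'_{j-1}\rangle .
\]
Summing first over $\nu'$ gives $\Phi(V)$, by Lemma~\ref{alem:sum} and the first
identity of Lemma~\ref{alem:tensor}. Summing first over $\nu$ gives $\Phi(V')$,
by the second identity. In either case the bounds omit no non-zero term. Indeed
all terms are non-negative, and in a non-zero term the outer variable has norm at
most $m$ by Lemma~\ref{alem:sum}, while $\|\nu'-\nu\|\le m$.
\end{proof}

\end{document}
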